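\documentclass[12pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsthm,amsmath,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{hypothesis}[theorem]{Hypothesis}

\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cov}{\textsc{Cover}}
\DeclareMathOperator{\tw}{\bf tw}
\DeclareMathOperator{\rw}{\bf rw}
\DeclareMathOperator{\mmw}{\bf mmw}
\DeclareMathOperator{\rk}{rk}

\title[Pull rank]{Pull rank: the exponent of covering problems in hereditary classes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Call a covering problem \emph{definable} if the sets to be hit are the tuples of vertices that satisfy a fixed first-order formula. Examples are $K_r$-\textsc{Cover} and, for any graph $H$, the problem of destroying all induced copies of $H$ by $k$ vertex deletions.

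We determine the best exponent for this family of problems on every hereditary graph class. Let $\alpha$ be the infimum of the numbers $a$ such that the $n$-vertex graphs of the class have rank-width $O(n^a)$. We prove that
\begin{itemize}
\item every definable covering problem can be solved on the class in randomized time $2^{O(k^{\alpha+\eps})}\cdot n^{O(1)}$, for every $\eps>0$; and
\item no exponent below $\alpha$ works for all these problems, unless \textsc{3-Sat} has circuits of size $2^{N^{1-\Omega(1)}}$ for infinitely many input sizes $N$.
\end{itemize}
In particular, induced copies of any fixed graph can be covered in time $2^{O(k^{1/2+\eps})}\cdot n^{O(1)}$ in map graphs and in fixed powers of minor-free graphs, without a representation.
\end{abstract}

\maketitle

\section{Introduction}

Given a graph $G$ and an integer $k$, the $K_r$-\cov{} problem asks for at most $k$ vertices that meet every $r$-clique. More generally, for a fixed graph $H$, the $H$-\cov{} problem asks for at most $k$ vertices that meet every induced copy of $H$. Branching solves these problems in time $2^{O(k)}n^{O(1)}$. This paper is about the graph classes where they can be solved in time $2^{O(k^\beta)}n^{O(1)}$ with $\beta<1$, and about the best value of $\beta$.

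The classical source of such algorithms is bidimensionality~\cite{DFHT}, which does not apply to $K_r$-\cov{} for $r\geq 3$. Berthe, Bougeret, Gon\c{c}alves and Raymond found a replacement.

\begin{theorem}[\cite{BBGR}]\label{th:bbgr}
Let $r\geq 2$, $\mu>0$ and $\alpha\in(0,1)$. Suppose that the $n$-vertex graphs of clique number $\omega$ in a hereditary class have treewidth $O(\omega^\mu n^\alpha)$ and $O(\omega^\mu n)$ cliques of order less than $r$. Then $K_r$-\cov{} can be solved on the class in time $2^{O(k^\beta)}n^{O(1)}$ for some $\beta<1$.
\end{theorem}

They ended with three questions. What is the best exponent? Which patterns other than cliques can be handled? Which hereditary classes admit such algorithms? Lokshtanov, Panolan, Saurabh, Xue and Zehavi answered the second one for copies that need not be induced.

\begin{theorem}[\cite{LPSXZ}]\label{th:lpsxz}
Suppose that the graphs of a hereditary class have balanced separators of size $O(\omega^\mu n^\alpha)$ with $\alpha<1$. For every finite family $\mathcal F$ of graphs there is $\beta<1$, depending on $\mathcal F$, such that the subgraphs isomorphic to members of $\mathcal F$ can be covered on the class in time $2^{O(k^\beta)}n^{O(1)}$.
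\end{theorem}

They asked in turn about induced copies. For minor-free graphs, Marx, Pilipczuk and Pilipczuk~\cite{MPP} recently reached the exponent $1/2$ for a wide range of problems that ask for a pattern on $k$ vertices.

Two observations indicate what a general answer can look like. First, the hypothesis of Theorem~\ref{th:lpsxz} is too weak for induced copies. Graphs with no independent set of size three satisfy it, since they have $O(\omega^2)$ vertices, and covering their non-edges is \textsc{Vertex Cover} in triangle-free graphs. Second, a single problem can be easy on a class for reasons specific to that problem: $K_3$-\cov{} is trivial on triangle-free graphs, and \textsc{Vertex Cover} is polynomial on perfect graphs and on claw-free graphs. We therefore follow the practice of algorithmic meta-theorems (see~\cite{GKS}) and ask for the classes on which a whole logically defined family of problems is easy.

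\subsection*{Our contribution}
Let $\psi(x_1,\dots,x_d)$ be a first-order formula about graphs whose vertices may carry colors. In the \emph{definable covering problem} $\psi$-\cov{} we are given a colored graph $G$ and an integer $k$. We must decide whether some set of at most $k$ vertices meets every tuple that satisfies $\psi$. This family contains $H$-\cov{} for every $H$ and the problems of Theorem~\ref{th:lpsxz}, with or without undeletable vertices.

We show that its complexity is governed by rank-width, the dense counterpart of treewidth. The \emph{rank exponent} of a graph class $\cG$ is
\[
\alpha(\cG)=\inf\{a\geq 0:\ \text{the $n$-vertex graphs of $\cG$ have rank-width } O(n^a)\}\in[0,1].
\]

\begin{theorem}\label{th:algo}
Let $\cG$ be a hereditary class, $\psi$ a formula and $\eps>0$. There is a randomized algorithm that solves $\psi$-\cov{} on $\cG$ in time
\[
2^{O(k^{\alpha(\cG)+\eps})}\cdot n^{O(1)}.
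\]
It never accepts a negative instance and accepts a positive one with probability at least $1/2$.
\end{theorem}

The exponent of $k$ does not depend on the problem; the degree of the polynomial factor does. To our knowledge, no subexponential algorithm was known on all classes with $\alpha(\cG)<1$, even for $K_4$-\cov{}. The usual dynamic programs do not give one, since their exponent is quadratic in the rank-width already for \textsc{Vertex Cover}~\cite{BKN}.

The exponent is optimal on \emph{every} hereditary class, under the following assumption.

\begin{hypothesis}\label{hyp}
For every $\gamma<1$ and every large enough $N$, no circuit of size $2^{N^\gamma}$ decides \textsc{3-Sat} on formulas with $N$ clauses.
\end{hypothesis}

This is a non-uniform version of the Exponential Time Hypothesis with a weaker exponent. The recently announced $2^{o(N)}$-time algorithms for \textsc{3-Sat} (see~\cite{KPSXZ}) run in time $2^{N^{1-o(1)}}$ and do not contradict it.

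For a formula $\phi(x,y)$ and a colored graph $G$, let $\phi(G)$ be the graph on $V(G)$ in which distinct vertices $u,v$ are adjacent when $\phi(u,v)$ or $\phi(v,u)$ holds. Let $\phi(\cG)$ be the class of all induced subgraphs of the graphs $\phi(G)$, where $G$ ranges over the colorings of the graphs of $\cG$.

\begin{theorem}\label{th:lower}
Assume Hypothesis~\ref{hyp}. Let $\cG$ be a hereditary class, $r\geq 2$ and $0<\beta<\alpha(\cG)$. There is a formula $\phi$ such that no randomized algorithm, given a colored $n$-vertex graph $G$ of $\cG$, solves $K_r$-\cov{} in $\phi(G)$ in time $2^{O(n^\beta)}$.
\end{theorem}

The problem in Theorem~\ref{th:lower} is a definable covering problem. Together, the two theorems give a characterization.

\begin{corollary}\label{cor:char}
Assume Hypothesis~\ref{hyp}. For every hereditary class $\cG$ and $r\geq2$, the following are equivalent:
\begin{enumerate}
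\item $\alpha(\cG)<1$;
\item for some $\beta<1$, every definable covering problem can be solved on $\cG$ in randomized time $2^{O(k^\beta)}n^{O(1)}$;
\item for some $\beta<1$, $K_r$-\cov{} can be solved in that time on each class $\phi(\cG)$.
\end{enumerate}
When they hold, the infimum of the possible $\beta$ is $\alpha(\cG)$ in both (2) and (3).
\end{corollary}

This answers the three questions of~\cite{BBGR} for the family of definable problems. It does not characterize the classes on which $K_r$-\cov{} alone is easy. Nor does Theorem~\ref{th:algo} subsume Theorems~\ref{th:bbgr} and~\ref{th:lpsxz}, which can exploit large cliques and apply, for instance, to pseudo-disk graphs.

The proofs also give an unconditional structural result.

\begin{theorem}\label{th:struct}
Let $\cG$ be a hereditary class.
\begin{enumerate}
\item For every formula $\phi$ we have $\alpha(\phi(\cG))\leq\alpha(\cG)$.
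\item If $0<\beta<\alpha(\cG)$, there is a formula $\phi$ such that, for infinitely many $n$, every subcubic graph with at most $n^\beta$ vertices and no isolated vertex has a subdivision with at most $n$ vertices in $\phi(\cG)$.
\end{enumerate}
\end{theorem}

Gajarsk\'y, Pilipczuk and Toru\'nczyk~\cite{GPT} conjectured that subdivisions of all walls can be defined in this way in every class of unbounded clique-width. Item~(2) proves this, with almost optimal sizes, for the hereditary classes with $\alpha(\cG)>0$. Item~(1) yields the following applications.

\begin{theorem}\label{th:apps}
For every $\eps>0$, every definable covering problem, and in particular $H$-\cov{} for every graph $H$, can be solved in randomized time $2^{O(k^{1/2+\eps})}n^{O(1)}$ on
\begin{enumerate}
\item graphs excluding a fixed minor;
\item $K_{t,t}$-subgraph-free string graphs;
\item map graphs; and
\item the complements and the fixed powers of the graphs in any of these classes.
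\end{enumerate}
No representation of the input graph is needed.
\end{theorem}

\subsection*{Our techniques}
We first set aside the classes in which all graphs can be defined. A theorem of Dreier, M\"ahlmann and Toru\'nczyk~\cite{DMT} shows that they have rank exponent $1$ and are hard. The remaining classes are called \emph{monadically dependent}.

The algorithm of~\cite{BBGR} relies on the fact that a set $P$ of vertices contains only linearly many small cliques. Our substitute is that, in a monadically dependent class, $|P|^{1+o(1)}$ vertices suffice to provide a witness for every tuple of $P$ and any fixed formula. The proof uses isolation in the style of Valiant and Vazirani~\cite{VV}. With a theorem from model theory~\cite{CS,EK}, it follows that a set of almost linear size represents all first-order types of tuples over $P$. The special case of neighborhoods was proved recently by Dreier, M\"ahlmann, McCarty, Pilipczuk and Toru\'nczyk~\cite{DMMPT}; our proof does not use their result.

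Next we replace $G$ by a sparse \emph{skeleton}, obtained by repeatedly merging vertices that have the same neighbors in a random sample. Merging near-twins is a known device, see~\cite{DMMPT}. What matters here is that a constant number of rounds suffices. As a result, $G$ and its skeleton can each be defined from the other by fixed formulas, and the treewidth of the skeleton matches the rank-width of $G$ up to a factor $n^{o(1)}$.

For the algorithm, we reduce $G$ to $k^{O(1)}$ vertices and cut the skeleton recursively. Each cut has a few exceptional vertices and a thick boundary that is unlikely to contain any given vertex. We guess the solution on the boundaries, as in Baker's technique and in~\cite{MPP}. The exceptional vertices are handled by the bound on types. Separators with exceptional vertices were studied by Dvo\v{r}\'ak~\cite{Dvorak}, and sampling paths from the dual of a separator linear program is used in~\cite{CEL}.

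For the lower bound we route an arbitrary subcubic graph through the skeleton along a multicommodity flow, following Marx~\cite{Marx}. We use the flow so sparingly that a constant number of colors identifies the routes.

\subsection*{Organization of the paper}
Section~\ref{sec:prelim} contains the definitions. Section~\ref{sec:indep} treats the classes that are not monadically dependent. Witnesses and types are counted in Section~\ref{sec:wit}, and the skeleton is built in Section~\ref{sec:skel}. The algorithm is in Section~\ref{sec:algo} and the lower bound in Section~\ref{sec:lower}. Section~\ref{sec:apps} contains the applications and Section~\ref{sec:open} some open problems.

\section{Preliminaries}\label{sec:prelim}

\subsection*{Running times}
The class $\cG$, the formulas, and numbers such as $\eps$ and $\delta$ are fixed, and hidden constants may depend on them. Some steps repeat a random experiment until a checkable condition holds. They take expected polynomial time and can be truncated in the usual way.

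\subsection*{Graphs}
A class is \emph{hereditary} if it is closed under taking induced subgraphs. A \emph{decomposition} of $G$ is a subcubic tree whose leaves are the vertices of $G$. Each edge of the tree splits $V(G)$ into a \emph{cut} $(A,B)$. The \emph{rank} of a cut is the rank over $\mathbb F_2$ of the $A\times B$ submatrix of the adjacency matrix.

The \emph{rank-width} $\rw(G)$ is the least $w$ such that all cuts of some decomposition have rank at most $w$~\cite{OS}. The \emph{maximum matching width} $\mmw(G)$ is defined in the same way, with the rank replaced by the minimum number of vertices covering the edges between $A$ and $B$. We have $\rw(G)\leq\mmw(G)$, and by~\cite{Vat},
\begin{equation}\label{eq:mmw}
\mmw(G)\leq \tw(G)+1\qquad\text{and}\qquad \tw(G)\leq 3\mmw(G).
\end{equation}

\subsection*{Hypergraphs and covers}
A hypergraph is a family of sets, and a \emph{cover} is a set that meets all of them. A formula $\psi(x_1,\dots,x_d)$ defines in $G$ the hypergraph of the sets $\{v_1,\dots,v_d\}$ such that $\psi(v_1,\dots,v_d)$ holds. It can be listed in polynomial time.

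\subsection*{Logic}
A \emph{colored graph of $\cG$} is a graph of $\cG$ with a fixed number of marked vertex sets, called colors, which may overlap. Formulas are first-order and may use adjacency, equality and colors. A relation built during a proof is \emph{definable} if it is defined by a formula that depends only on the fixed data, once a bounded number of sets have been marked with new colors.

For $P\subseteq V(G)$ and tuples $\bar a,\bar a'$ of the same length, we write $\bar a\equiv^P_m\bar a'$ if they satisfy the same formulas of quantifier rank at most $m$ with any number of parameters from $P$. By the Ehrenfeucht--Fra\"iss\'e theorem, $\bar a\equiv^P_{m+1}\bar a'$ holds exactly when the extensions of $\bar a$ and of $\bar a'$ by one vertex fall in the same classes of $\equiv^P_m$. The relation $\equiv_0^P$ is definable, so $\equiv^P_m$ is definable for every fixed $m$.

A class $\cG$ is \emph{monadically dependent} if no $\phi(\cG)$ is the class of all graphs. Since formulas can be composed, every $\phi(\cG)$ is then monadically dependent too. We use three known results.

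\begin{theorem}[\cite{AA,NO}]\label{th:nd}
In a monadically dependent class that is closed under subgraphs, the $n$-vertex graphs have $O(n^{1+\eps})$ edges, for every $\eps>0$.
\end{theorem}

Every formula has bounded VC-dimension on the colored graphs of a monadically dependent class~\cite{BS}. So the theorem on uniform definability of types over finite sets applies to their common theory, and gives the following.

\begin{theorem}[\cite{CS,EK}]\label{th:udtfs}
Let $\cG$ be monadically dependent. For every formula $\phi(\bar x;\bar y)$ there is a formula $\theta(\bar z;\bar y)$ with the following property. For every colored graph of $\cG$, every set $P$ of at least two vertices and every tuple $\bar a$, there is a tuple $\bar p$ from $P$ such that $\phi(\bar a;\bar b)\Leftrightarrow\theta(\bar p;\bar b)$ for all tuples $\bar b$ from $P$.
\end{theorem}

The \emph{Gaifman graph} of a structure joins two elements if they occur together in some relation.

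\begin{theorem}[\cite{Gaifman}, see~\cite{PST}]\label{th:local}
For all $q,d$ there are $\rho,m$ with the following property. In a structure with unary and binary relations, let $A,B,Z$ be sets such that every $A$--$B$ path of length at most $\rho$ in the Gaifman graph meets $Z$. If two tuples $\bar a\equiv^Z_m\bar a'$ from $A$ have length at most $d$, then they satisfy the same formulas of quantifier rank at most $q$ with at most $d$ parameters from $B$.
\end{theorem}

This is stated for graphs in~\cite{PST}, and the same proof applies. One isolates the elements of $Z$, records them and their former neighbors by colors, and applies Gaifman's theorem, whose bounds do not depend on the number of colors.

\section{Dealing with independent classes}\label{sec:indep}

A class that is not monadically dependent contains, as induced subgraphs, arbitrarily large flipped star, clique or half-graph crossings of some fixed length, or arbitrarily large comparability grids~\cite{DMT}. We only need the following consequence.

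\begin{theorem}[from~\cite{DMT}]\label{th:dmt}
Let $\cG$ be hereditary and not monadically dependent. There are $h\geq1$, a relation $\lhd\in\{=,\leq\}$ and a set $I\subseteq\{0,\dots,h\}$ such that for every $N$ some $G_N\in\cG$ is partitioned into layers
\[
L_0=\{a_i\}_{i\leq N},\qquad L_t=\{c^t_{i,j}\}_{i,j\leq N}\quad(1\leq t\leq h),\qquad L_{h+1}=\{b_j\}_{j\leq N}
\]
as follows. After complementing the edges between $L_t$ and $L_{t+1}$ for each $t\in I$, the edges between consecutive layers are exactly the pairs $a_{i'}c^1_{i,j}$ with $i'\lhd i$, the pairs $c^t_{i,j}c^{t+1}_{i,j}$, and the pairs $c^h_{i,j}b_{j'}$ with $j'\lhd j$.
\end{theorem}

Nothing is claimed about the other pairs of vertices. For crossings the statement is part of their definition. For the comparability graph of the product order on $\{0,\dots,N\}^2$, take $h=1$, $a_i=(i,0)$, $b_j=(0,j)$ and $c^1_{i,j}=(i,j)$.

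Let $F^{(h)}$ denote the graph obtained by subdividing every edge of $F$ exactly $h$ times.

\begin{lemma}\label{lem:indep}
Let $\cG$ be as in Theorem~\ref{th:dmt}. There is a formula $\phi$ such that, for every bipartite subcubic graph $F$ with at most $N$ vertices and no isolated vertex, some colored induced subgraph $G_F$ of $G_N$ satisfies $\phi(G_F)\cong F^{(h)}$. Moreover, $\alpha(\cG)=1$.
\end{lemma}

\begin{proof}
Identify the two sides of $F$ with subsets of $L_0$ and $L_{h+1}$. Let $G_F$ be induced by these vertices and by $c^1_{i,j},\dots,c^h_{i,j}$ for every edge $a_ib_j$ of $F$. Color it by layers. A formula can then undo the complementations, which settles the case where $\lhd$ is equality. If $\lhd$ is $\leq$, the neighborhoods in $L_1$ of the vertices $a_i$ decrease strictly with $i$, because $F$ has no isolated vertex. Thus $a_i$ is the neighbor of $c^1_{i,j}$ in $L_0$ with the smallest neighborhood in $L_1$. The vertex $b_j$ is recognized in the same way. This gives $\phi$.

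Let $(A,B)$ be a cut of $G_F$ of rank $w$. The edges of $F^{(h)}$ between $L_t\cap A$ and $L_{t+1}\cap B$ form disjoint stars with at most three edges each, so at least a third of them form a matching. In a suitable order, the ends of this matching span a triangular submatrix with ones on the diagonal, or the complement of such a matrix. The matching therefore has at most $w+1$ edges. Summing over $t$ and over the two sides, at most $6(h+1)(w+1)$ edges of $F^{(h)}$ cross the cut.

By~\eqref{eq:mmw} we get $\tw(F)=O(\rw(G_F)+1)$. Bipartite cubic expanders have linear treewidth, and $G_F$ has $O(|V(F)|)$ vertices. Hence $\alpha(\cG)=1$.
\end{proof}

\section{Picking witnesses}\label{sec:wit}

In this section and the next, $\cG$ is hereditary and monadically dependent, and $G$ is a colored graph of $\cG$. We write $a\lesssim b$ if for every $\eps>0$ we have $a\leq C_\eps(b+2)^{1+\eps}$, where $C_\eps$ depends only on $\eps$ and on the fixed data. Such bounds can be composed a bounded number of times.

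A function of $d$ arguments from $P$ could take $|P|^d$ values. The first lemma says that a definable one takes almost linearly many.

\begin{lemma}\label{lem:image}
Fix a formula $\phi(\bar y,x)$ and an integer $c$. Let $P,X\subseteq V(G)$. Suppose that for every $x\in X$ there is a tuple $\bar p$ from $P$ such that $\{x'\in X:\phi(\bar p,x')\}$ contains $x$ and has at most $c$ elements. Then $|X|\lesssim|P|$.
\end{lemma}

\begin{proof}
Let $d$ be the length of $\bar y$. We may assume $d\geq1$ and $|P|\geq2$. Choose a uniformly random subset $X'$ of $X$. For $\bar p\in P^d$, let $f(\bar p)$ be the vertex $x\in X'$ with $\phi(\bar p,x)$, if there is exactly one. Each $x\in X$ is a value of $f$ with probability at least $2^{-c}$. So for some choice of $X'$, the definable partial function $f$ has an image $X_0$ with $|X_0|\geq2^{-c}|X|$.

We now select preimages, one coordinate at a time. We build sets $X_0\supseteq X_1\supseteq\dots\supseteq X_d$ and definable functions $g_j\colon X_j\to P$ such that, for $x\in X_j$, the tuple $(g_1(x),\dots,g_j(x))$ extends to a preimage of $x$.

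For $x\in X_{j-1}$, let $F_x\neq\emptyset$ be the set of possible $j$-th coordinates, given the first $j-1$. Choose an integer $t\geq 0$ such that $2^{t-1}<|F_x|\leq2^t$ for a fraction $\Omega(1/\log|P|)$ of the vertices $x$. Put each vertex of $P$ in a set $R$ independently with probability $2^{-t-1}$. Each of these $x$ has $|F_x\cap R|=1$ with probability at least $1/8$. Fix $R$ so that this holds for at least an eighth of them, let $X_j$ be the set of the successful ones, and let $g_j(x)$ be the element of $F_x\cap R$. Marking $R$ makes $g_j$ definable. In the end $|X|=O(\log^d|P|)\cdot|X_d|$, and $(g_1,\dots,g_d)$ is injective on $X_d$.

Let $Y_j\subseteq X_d$ contain one vertex for each value of $(g_1,\dots,g_j)$ on $X_d$. Then $|Y_1|\leq|P|$ and $Y_d=X_d$. For $j<d$ we form a digraph on $Y_j\cup P$. Each $x\in Y_{j+1}$ contributes an arc from the vertex of $Y_j$ that agrees with $x$ on $g_1,\dots,g_j$ to the vertex $g_{j+1}(x)$. Distinct vertices $x$ contribute distinct arcs.

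By marking a subset of $Y_{j+1}$, one fixed formula defines any subgraph of the underlying simple graph. These graphs and their subgraphs thus form a monadically dependent class, and Theorem~\ref{th:nd} applies. There are at most $|P|$ loops and each edge comes from at most two arcs, so $|Y_{j+1}|\lesssim|Y_j|+|P|$. By induction $|X_d|\lesssim|P|$.
\end{proof}

Given $\phi(\bar x;\bar y)$ and $P\subseteq V(G)$, call $Q\subseteq V(G)$ a \emph{witness set} if, for every tuple $\bar p$ from $P$ such that $\phi(\bar a;\bar p)$ holds for some $\bar a$, this holds for some $\bar a$ from $Q$. An inclusion-minimal witness set can be found greedily in polynomial time.

\begin{lemma}[picking witnesses]\label{lem:witness}
Every inclusion-minimal witness set $Q$ satisfies $|Q|\lesssim|P|$.
\end{lemma}

\begin{proof}
Say that $u$ is \emph{essential} for $\bar p$ if some tuple $\bar a$ from $Q$ satisfies $\phi(\bar a;\bar p)$ and every such tuple contains $u$. This relation is definable, and each $\bar p$ has at most $|\bar x|$ essential vertices. By minimality, each vertex of $Q$ is essential for some tuple from $P$. Apply Lemma~\ref{lem:image} with $X=Q$.
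\end{proof}

As a first consequence, we can discard most of the graph without changing a formula on a given set.

\begin{lemma}\label{lem:shrink}
For every formula $\psi(\bar x)$ there is a formula $\psi'(\bar x)$ with the following property. Given $G$ and $U\subseteq V(G)$, one can compute in polynomial time a set $U'\supseteq U$ with $|U'|\lesssim|U|$ and a coloring of $G[U']$, in which $\psi'$ holds exactly for the tuples from $U$ that satisfy $\psi$ in $G$.
\end{lemma}

\begin{proof}
Write $\psi$ in prenex form with quantified variables $z_1,\dots,z_q$, and let $\psi_j(\bar x,z_1,\dots,z_j)$ be what remains after removing the first $j$ quantifiers. Put $U_0=U$. Obtain $U_j$ by adding to $U_{j-1}$ a minimal witness set for the variable $z_j$, with parameters from $U_{j-1}$. We take it for $\psi_j$ if $z_j$ is existential and for $\neg\psi_j$ otherwise. By Lemma~\ref{lem:witness}, $U'=U_q$ satisfies $|U'|\lesssim|U|$.

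Mark the sets $U_j$. Let $\psi'$ require $\bar x$ to lie in $U$ and restrict each $z_j$ to $U_j$. By downward induction on $j$, the restricted version of $\psi_j$ in $G[U']$ agrees with $\psi_j$ in $G$ on all tuples from $U_j$. The case $j=0$ is the statement.
\end{proof}

The second consequence is the bound on types.

\begin{lemma}\label{lem:types}
Fix $m$ and $d$. For all $P,K\subseteq V(G)$ there is $Q\subseteq K$ with $|Q|\lesssim|P|$ such that every $d$-tuple from $K$ is $\equiv^P_m$-equivalent to a $d$-tuple from $Q$.
\end{lemma}

\begin{proof}
We start with finitely many formulas in place of $\equiv^P_m$.

\begin{claim}\label{cl:trace}
Fix formulas $\phi_1(\bar x;\bar y),\dots,\phi_t(\bar x;\bar y)$. For all $P',K\subseteq V(G)$ there is $Q\subseteq K$ with $|Q|\lesssim|P'|$ such that for every $\bar a$ from $K$ some $\bar a'$ from $Q$ satisfies $\phi_i(\bar a;\bar b)\Leftrightarrow\phi_i(\bar a';\bar b)$ for all $i$ and all $\bar b$ from $P'$.
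\end{claim}

\begin{proof}
We may assume $|P'|\geq2$. Let $\theta_i$ be given by Theorem~\ref{th:udtfs} for $\phi_i$. Consider the formula in $\bar x$, with parameters $\bar z_1,\dots,\bar z_t$, which says that $\bar x$ lies in $K$ and that $\phi_i(\bar x;\bar y)\Leftrightarrow\theta_i(\bar z_i;\bar y)$ for all $i$ and all $\bar y$ from $P'$. Every $\bar a$ from $K$ satisfies it for some parameters from $P'$. Hence a minimal witness set is a suitable $Q$, by Lemma~\ref{lem:witness}.
\end{proof}

We prove the lemma by induction on $m$, for all $d$ at once. For $m=0$, apply the claim to $P'=P$ and the atomic formulas in $\bar x$ and one more variable.

For the inductive step, let $P'$ with $|P'|\lesssim|P|$ contain a representative of every $\equiv^P_m$-class of $(d+1)$-tuples of $V(G)$. The $\equiv^P_{m+1}$-class of $\bar a$ is determined by the set of tuples $\bar b$ from $P'$ that satisfy $\exists z\,(\bar az\equiv^P_m\bar b)$. This is a definable relation between $\bar a$ and $\bar b$, so the claim applies again.
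\end{proof}

\begin{lemma}\label{lem:cut}
Fix a formula $\phi(x,y)$ and let $(A,B)$ be a cut of $G$ of rank $w$. The number of distinct sets $\{b\in B:\phi(a,b)\}$ with $a\in A$ is $\lesssim w$.
\end{lemma}

\begin{proof}
Let $P\subseteq B$ index a basis of the columns of the $A\times B$ submatrix, so $|P|=w$. Two vertices of $A$ with the same neighbors in $P$ have the same neighbors in $B$. Mark $A$ with a color, and let $q$ be the quantifier rank of $\phi$.

Suppose that $a,a'\in A$ satisfy $a\equiv^P_qa'$, and let $b\in B$. Duplicator wins the $q$-round Ehrenfeucht--Fra\"iss\'e game on $(G,a,b)$ and $(G,a',b)$ as follows. She answers a move in $B$ by the same vertex. She answers a move in $A$ by the strategy given by $a\equiv^P_qa'$; this answer lies in $A$ and has the same neighbors in $P$, hence in $B$. Therefore $\phi(a,b)\Leftrightarrow\phi(a',b)$. By Lemma~\ref{lem:types}, the number of classes of $\equiv^P_q$ is $\lesssim w$.
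\end{proof}

\section{Building a skeleton}\label{sec:skel}

Fix $\delta\in(0,1)$ and let $L=\lceil2/\delta\rceil+1$. Consider sets $V(G)=V_0\supseteq V_1\supseteq\dots\supseteq V_L$ and $R_i\subseteq V_i$ for $i<L$, such that $V_{i+1}$ contains exactly one vertex from each class of vertices of $V_i$ with the same neighbors in $R_i$. For $u\in V_i$, let $p_i(u)$ be the vertex of $V_{i+1}$ in the class of $u$. Define the binary relations
\[
P_i=\{(u,p_i(u)):u\in V_i\},\qquad
C_i=\{(u,v)\in V_i^2: v\in N(u)\mathbin{\triangle}N(p_i(u))\}.
\]
We call their pairs \emph{arcs}. If $|V_L|=1$, the structure $\Sigma$ on $V(G)$ formed by these relations, the sets $V_i$ and the colors of $G$ is a \emph{skeleton} of $G$. We write $\Gamma$ for its Gaifman graph.

\begin{lemma}\label{lem:skeleton}
One can compute in expected polynomial time a skeleton of $G$ in which every vertex has $O(n^\delta)$ outgoing arcs.
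\end{lemma}

\begin{proof}
We may assume that $n$ is large. If $|V_i|\leq n^\delta$, take $R_i=\emptyset$, so that $|V_{i+1}|=1$. Otherwise put each vertex of $V_i$ in $R_i$ independently with probability $3n^{-\delta}\ln n$.

Two vertices whose neighborhoods differ on more than $n^\delta$ vertices of $V_i$ have the same neighbors in $R_i$ with probability at most $n^{-3}$. So with probability at least $1/2$ this happens for no such pair, and in addition $|R_i|\leq9|V_i|n^{-\delta}\ln n$. We resample until both conditions hold. Each vertex then has at most $n^\delta$ outgoing arcs in $C_i$.

By Lemma~\ref{lem:types} we have $|V_{i+1}|\lesssim|R_i|$, hence $|V_{i+1}|\leq|V_i|n^{-\delta/2}$ for large $n$. It follows that $|V_L|=1$.
\end{proof}

From now on $\Sigma$ is such a skeleton. Its relations are definable in $G$, by marking the sets $V_i$ and $R_i$. Conversely, view $P_i$, $C_i$ and the adjacency matrix $M_i$ of $G[V_i]$ as $V(G)\times V(G)$ matrices over $\mathbb F_2$, padded with zeros. Applying the definition of $C_i$ twice gives, for $u,v\in V_i$,
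\[
M_i[u,v]=M_{i+1}[p_i(u),p_i(v)]+C_i[u,v]+C_i[v,p_i(u)].
\]
In matrix form,
\begin{equation}\label{eq:matrix}
M_i=P_iM_{i+1}P_i^{\top}+C_i+P_iC_i^{\top},\qquad M_L=0.
\end{equation}
As $L$ is a constant, the adjacency relation of $G$ is defined in $\Sigma$ by a fixed formula.

The next two lemmas compare the widths of $G$ and $\Gamma$.

\begin{lemma}\label{lem:rwtw}
We have $\rw(G)\leq5L(\tw(\Gamma)+1)$.
\end{lemma}

\begin{proof}
Let $t=\tw(\Gamma)+1$. By~\eqref{eq:mmw}, there is a decomposition in which the edges of $\Gamma$ across each cut $(A,B)$ are covered by $t$ vertices. Fix such a cut and put $\kappa(M)=\rk M[A,B]+\rk M[B,A]$. Then $\kappa(P_i)$ and $\kappa(C_i)$ are at most $2t$.

The function $\kappa$ is invariant under transposition and subadditive on sums. It is also subadditive on products, because
\[
(MM')[A,B]=M[A,A]\,M'[A,B]+M[A,B]\,M'[B,B].
\]
So~\eqref{eq:matrix} gives $\kappa(M_i)\leq\kappa(M_{i+1})+10t$. The rank of the cut in $G$ is $\kappa(M_0)/2\leq5Lt$.
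\end{proof}

\begin{lemma}\label{lem:small}
Suppose that the graphs of $\cG$ have rank-width $O(n^\alpha)$, with $\alpha\in(0,1)$. Then $\tw(\Gamma[U])=O(n^{2\delta}|U|^\alpha)$ for every $U\subseteq V(G)$.
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:shrink} to $U$ and the formula defining the arcs. The arcs inside $U$ are then defined by a fixed formula in a coloring of $G[U']$, where $|U'|\lesssim|U|$. Since $\cG$ is hereditary, $G[U']$ has a decomposition whose cuts have rank $O(|U'|^\alpha)$.

Let $(A,B)$ be one of these cuts. By Lemma~\ref{lem:cut}, the vertices of $A\cap U$ have $O(|U|^{\alpha+\delta})$ distinct out-neighborhoods in $B\cap U$. Each has $O(n^\delta)$ elements, and their union covers all arcs from $A\cap U$ to $B\cap U$. The same holds in the other direction. Hence $\mmw(\Gamma[U])=O(n^\delta|U|^{\alpha+\delta})$, and we conclude with~\eqref{eq:mmw}.
\end{proof}

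\section{Pull rank}\label{sec:algo}

We now prove Theorem~\ref{th:algo}. Even after preprocessing, the skeleton has many more than $k$ vertices, so its treewidth is too large to be used directly. We will only use the treewidth of its subgraphs on about $k$ vertices. We need the following standard tool.

\begin{theorem}[see~\cite{Bartal,FRT}]\label{th:padded}
Given an $n$-vertex graph with positive edge lengths and $\Delta>0$, one can sample in polynomial time a partition of its vertices such that any two vertices in the same part are at distance less than $\Delta$, and every ball of radius $\sigma$ meets more than one part with probability $O(\sigma\log n/\Delta)$.
\end{theorem}

\begin{lemma}\label{lem:split}
There is a constant $c_0$ such that the following holds for every fixed $\rho\geq1$. Let $\Gamma$ be an $n$-vertex graph and let $s,\ell$ be positive integers. Suppose that all subgraphs of $\Gamma$ with at most $c_0s\ell\log n$ vertices have treewidth less than $s$. Given $C\subseteq V(\Gamma)$ with $|C|\geq2$, one can sample in expected polynomial time a partition of $C$ and sets $Z\subseteq V(\Gamma)$ and $T\subseteq C$ such that:
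\begin{enumerate}
\item every part has at most $0.96|C|$ vertices;
\item $|Z|=O(s\log n)$, and each vertex is in $T$ with probability $O(\log n/\ell)$;
\item every path of $\Gamma$ of length at most $\rho$ that joins two vertices of $C\setminus T$ in different parts meets $Z$.
\end{enumerate}
\end{lemma}

\begin{proof}
Call an oriented path \emph{short} if it has both ends in $C$ and at most $\ell$ vertices; it may be a single vertex. Consider the linear program that maximizes $\sum_Qf_Q$ over nonnegative weights on the short paths, subject to
\[
\sum_{Q\text{ from }u\text{ to }v}f_Q\leq\frac1{|C|^2}\quad(u,v\in C),\qquad
\sum_{Q\ni v}f_Q\leq\frac1{20s}\quad(v\in V(\Gamma)).
\]

\begin{claim}
The optimum is less than $0.9$.
\end{claim}

\begin{proof}
Suppose not, and let $f$ be optimal. Let $m=\Theta(s\log n)$ be a multiple of $6$, with a large enough hidden constant. Take an expander $J$ on $\{1,\dots,m\}$ that is a union of a constant number of perfect matchings, such that every bipartition with both sides of size at least $m/3$ cuts more than a fifth of its edges. (A union of sufficiently many random perfect matchings has this property.)

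Choose $t_1,\dots,t_m\in C$ independently and uniformly. For each edge $ij$ of $J$, with $i<j$, independently select at most one short path from $t_i$ to $t_j$, taking $Q$ with probability $|C|^2f_Q$. Say that an edge of $J$ \emph{fails} for a set $Y$ if it receives no path or if its path meets $Y$.

If $|Y|\leq s$, an edge fails with probability at most $0.1+0.05$. Within one perfect matching these events are independent. By the Chernoff bound, more than a fifth of the edges of $J$ fail for $Y$ with probability $e^{-\Omega(m)}$. There are at most $(n+1)^s$ sets $Y$, so for some outcome this happens for none of them.

The vertices $t_i$ and the selected paths form a subgraph $H$ with $O(m\ell)$ vertices. For a suitable $c_0$ it has treewidth less than $s$. So there is a set $Y$ of at most $s$ vertices such that the components of $H-Y$ can be grouped into two sides, each containing $t_i$ for at most $2m/3$ indices $i$. Distribute the indices with $t_i\in Y$ so that each side gets at least $m/3$ indices. All edges of $J$ between the two sides fail for $Y$, a contradiction.
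\end{proof}

By duality there are numbers $x_v,y_{uv}\geq0$ such that
\[
\sum_vx_v\leq18s,\qquad\frac1{|C|^2}\sum_{u,v\in C}y_{uv}<0.9,\qquad y_{uv}+\sum_{w\in Q}x_w\geq1
\]
for every short path $Q$ from $u$ to $v$. They can be computed in polynomial time, since a violated constraint is found by a shortest path computation with a bound on the number of vertices.

Give each edge $uv$ the length $x_u+x_v+2/\ell$, and apply Theorem~\ref{th:padded} with $\Delta=0.01$. The partition of $C$ is the restriction of the resulting partition. Call a ball \emph{broken} if it meets more than one part. Let $Z$ be the set of vertices $v$ whose ball of radius $4\rho x_v$ is broken. Let $T$ be the set of vertices of $C$ whose ball of radius $4\rho/\ell$ is broken.

For (1), let $C'$ be a part of $C$ with at least two vertices. Any two vertices $u,v\in C'$, equal or not, are joined by a short path of $x$-weight less than $0.01$. So $y_{uv}>0.99$, which gives $(|C'|/|C|)^2<0.9/0.99$ and $|C'|\leq0.96|C|$. Parts with one vertex also satisfy this bound.

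For (2), the expected size of $Z$ is $O(\log n\cdot\sum_vx_v)=O(s\log n)$, and each vertex is in $T$ with probability $O(\log n/\ell)$. We resample until $|Z|$ is at most twice the bound on its expectation. This at most doubles the probabilities.

For (3), take such a path and let $v$ maximize $x_v$ on it. Its total length in the new metric is at most $2\rho(x_v+1/\ell)$. If $x_v\leq1/\ell$, then its ends are in $T$, which is excluded. Otherwise the path lies in the ball of radius $4\rho x_v$ around $v$, so $v\in Z$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:algo}]
Let $d$ be the number of free variables of $\psi$. If $\alpha(\cG)=1$, or if $k$ is bounded by a constant, we branch in time $d^kn^{O(1)}$. Otherwise $\cG$ is monadically dependent by Lemma~\ref{lem:indep}. It suffices to take $\alpha\in(0,1)$ such that $\cG$ has rank-width $O(n^\alpha)$, and to reach the exponent $\alpha+\eps$ for every $\eps\in(0,1)$. The algorithm has four steps.

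\smallskip\noindent\emph{Step 1: shrinking the graph.}
By the sunflower lemma, we can find in polynomial time $O(k^d)$ sets of the hypergraph defined by $\psi$ that have the same covers of size at most $k$ as the whole hypergraph (see~\cite{book}). Let $U$ be their union. The sets of the hypergraph contained in $U$ again have the same covers of size at most $k$.

By Lemma~\ref{lem:shrink}, these sets are defined by a fixed formula in a colored induced subgraph with $\lesssim k^d$ vertices. We rename this formula $\psi$, this subgraph $G$ and this hypergraph $\cH$. From now on $n\leq k^{d+1}$.

\smallskip\noindent\emph{Step 2: cutting the skeleton.}
Put
\[
\gamma=\frac\eps4,\qquad\delta=\frac{(1-\alpha)\gamma}{4(d+1)},\qquad s=\lceil k^{\alpha+\gamma}\rceil,\qquad\ell=\lceil k^{1-\alpha}\rceil,
\]
and compute a skeleton $\Sigma$ by Lemma~\ref{lem:skeleton}. By Lemma~\ref{lem:small}, the subgraphs of $\Gamma$ with at most $c_0s\ell\log n$ vertices have treewidth
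\[
O\bigl(k^{(1-\alpha)\gamma/2}\cdot k^{\alpha(1+\gamma)}\log k\bigr),
\]
which is less than $s$ for large $k$. So Lemma~\ref{lem:split} applies.

By~\eqref{eq:matrix}, $\psi$ translates to a fixed formula about $\Sigma$, of quantifier rank $q$, say. Let $\rho$ and $m$ be given by Theorem~\ref{th:local} for $q+d$ and $d$. Apply Lemma~\ref{lem:split} to $C=V(G)$, and recursively to every part with at least two vertices. The recursion has depth $O(\log n)$. From now on $T$ denotes the union of all the sets $T$ produced. Each vertex is in $T$ with probability $O(\log^2n/\ell)$.

Make the recursion tree binary by merging the children of each node one at a time. For a node of this binary tree, let $A$ be the set of vertices below it that are not in $T$, and let $B=V(G)\setminus(A\cup T)$. Let $Z_A$ be the union of the sets $Z$ produced by the calls at this node and above it, where a merged node belongs to the call whose parts it merges. Any two vertices $u\in A$ and $v\in B$ were put in different parts by one of these calls. Therefore
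\begin{equation}\label{eq:sep}
|Z_A|=O(s\log^2n),\quad\text{and $Z_A$ meets every $A$--$B$ path of $\Gamma$ of length at most $\rho$.}
\end{equation}

\smallskip\noindent\emph{Step 3: guessing the solution on $T$.}
Suppose that $S$ is a cover with $|S|\leq k$. By Markov's inequality, with probability at least $3/4$ we have $|S\cap T|=O(k\log^2n/\ell)=O(k^\alpha\log^2k)$. We try all sets $S_0\subseteq T$ within this bound. For each of them we look for a smallest cover whose intersection with $T$ is $S_0$.

\smallskip\noindent\emph{Step 4: dynamic programming.}
At a node with sets $A$ and $B$, the \emph{signature} of $X\subseteq A$ is the family
\[
\{e\cap B:\ e\in\cH,\ e\cap(S_0\cup X)=\emptyset\}.
\]
It can be computed in polynomial time.

\begin{claim}\label{cl:sign}
At each node there are $n^{O((s\log^2n)^{1+\delta})}$ distinct signatures.
\end{claim}

\begin{proof}
Mark $T\setminus S_0$ with a new color, in $G$ and in $\Sigma$. Split the variables of $\psi$ in any way into three groups $\bar x,\bar y,\bar z$. Let $\chi(\bar x,\bar y)$ say that $\psi$ holds for some $\bar z$ from $T\setminus S_0$. In $\Sigma$, this is a formula of quantifier rank at most $q+d$.

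The relations of $\Sigma$ are definable in $G$. So there is a constant $m'$ such that $\equiv^{Z_A}_{m'}$ in $G$, with the sets $V_i$ and $R_i$ marked, implies $\equiv^{Z_A}_m$ in $\Sigma$. By~\eqref{eq:sep} and Theorem~\ref{th:local}, any two tuples $\bar a\equiv^{Z_A}_{m'}\bar a'$ from $A$ satisfy
\[
\chi(\bar a,\bar b)\Leftrightarrow\chi(\bar a',\bar b)\qquad\text{for all $\bar b$ from $B$.}
\]

Now let $X\subseteq A$. By Lemma~\ref{lem:types}, there is $Q\subseteq A\setminus X$ with $|Q|\lesssim|Z_A|$ that represents all $\equiv^{Z_A}_{m'}$-classes of tuples from $A\setminus X$ of length at most $d$. Consider a tuple that satisfies $\psi$ and avoids $S_0\cup X$. We can replace its entries in $A$ by an equivalent tuple from $Q$, keep its entries in $B$, and choose suitable entries in $T\setminus S_0$, so that $\psi$ still holds.

Thus the signature of $X$ is contained in that of $A\setminus Q$. The reverse inclusion holds because $X\subseteq A\setminus Q$. So the number of signatures is at most the number of possible sets $Q$.
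\end{proof}

For each node we store one smallest set $X$ with each signature. This is immediate at the leaves. Consider a node with children $A_1$ and $A_2$. The signature of $X_1\cup X_2$ is determined by $X_2$ and the signature of $X_1$, and symmetrically. So replacing first $X_1$ and then $X_2$ by stored sets preserves it and does not increase the size. It is therefore enough to examine the unions of two stored sets.

At the root, $S_0\cup X$ is a cover exactly when the signature of $X$ is empty. We accept if we find a cover of size at most $k$. Since $(\alpha+\gamma)(1+\delta)<\alpha+2\gamma$ and $n\leq k^{d+1}$, Steps 2 to 4 take time $2^{O(k^{\alpha+\eps})}$. Truncating the resampling steps leaves a success probability of at least $1/2$.
\end{proof}

\section{Drawing hard instances}\label{sec:lower}

We turn to Theorem~\ref{th:lower}. The following consequence of the Leighton--Rao theorem is the starting point of Marx's embedding theorem.

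\begin{theorem}[\cite{LR}, see~{\cite[Section 3]{Marx}}]\label{th:flow}
Every $n$-vertex graph of treewidth $w\geq1$ has a nonempty set $W$ of vertices and, for all $u,v\in W$, a probability distribution on $u$--$v$ paths with the following property. If $u$ and $v$ are independent and uniform in $W$, each vertex lies on the random $u$--$v$ path with probability $O(\log n/w)$.
\end{theorem}

The distributions solve a linear program, so they can be given by polynomially many bits. In this section, \emph{computing} a graph means doing so in expected time $n^{O(1)}$, with $n^{O(1)}$ bits of advice that depend only on $n$.

We first draw a subcubic graph in a graph of the class, allowing the routes to overlap a bounded number of times.

\begin{lemma}\label{lem:draw}
Let $\cG$ be hereditary and $0<\beta<\alpha(\cG)$. There are an integer $c$, a formula $\phi$ and infinitely many $n$ with the following property. Given a bipartite subcubic graph $F$ with at most $n^\beta$ vertices and no isolated vertex, one can compute a colored graph $G$ of $\cG$ with at most $n$ vertices, a subdivision $\tilde F$ of $F$ and a map $\eta\colon V(\tilde F)\to V(G)$ such that:
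\begin{enumerate}
\item every vertex of $G$ has at most $c$ preimages;
\item the edges of $\phi(G)$ are the pairs $\eta(x)\eta(y)$ with $xy\in E(\tilde F)$ and $\eta(x)\neq\eta(y)$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $\cG$ is not monadically dependent, this follows from Lemma~\ref{lem:indep} with $c=1$, the advice being $G_N$ for $N=\lfloor n^\beta\rfloor$. So suppose that $\cG$ is monadically dependent, and fix $\delta>0$ with $\beta+3\delta<\alpha(\cG)$. For infinitely many $n$, some $n$-vertex graph $G\in\cG$ has rank-width at least $n^{\beta+3\delta}$.

Take a skeleton of $G$ as in Lemma~\ref{lem:skeleton}. For each vertex $u$, let $Z_u$ consist of $u$ and its out-neighbors, so $|Z_u|=O(n^\delta)$. Let $\Gamma^+$ be the graph obtained by turning every $Z_u$ into a clique. It contains $\Gamma$, so its treewidth is $\Omega(n^{\beta+3\delta})$ by Lemma~\ref{lem:rwtw}.

Apply Theorem~\ref{th:flow} to $\Gamma^+$. By taking shortcuts, we may assume that all the paths are induced in $\Gamma^+$. The advice consists of $G$, its skeleton and these distributions.

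Map the vertices of $F$ to independent uniform vertices of $W$. For each edge of $F$, independently draw a random path between the images of its ends. This defines $\tilde F$ and $\eta$; an edge whose path is a single vertex is left unsubdivided. For a fixed $u$, the expected number of paths that meet $Z_u$ is
\[
O\bigl(n^\beta\cdot n^\delta\cdot n^{-\beta-3\delta}\log n\bigr)\leq n^{-\delta}
\]
when $n$ is large.

Split the edges of $F$ into five matchings. Within a matching the paths are independent, so $t=\lceil2/\delta\rceil$ of them meet $Z_u$ with probability at most $n^{-\delta t}\leq n^{-2}$. With probability at least $1-5/n$, every $Z_u$ thus meets at most $5t$ paths. We resample until this holds.

An induced path has at most two vertices in a clique. So at most $c=10t$ vertices of $\tilde F$ are mapped into each $Z_u$. As $u\in Z_u$, this gives (1).

It remains to define the graph $\Lambda$ described in (2). It has maximum degree at most $3c$. Let $U$ be the image of $\eta$. For each edge $vv'$ of $\Lambda$, choose a vertex $u$ with $v,v'\in Z_u$, and draw arrows from both $v$ and $v'$ to all other vertices of $Z_u\cap U$. At most $3c^2$ arrows leave each vertex. So we can label $U$ with $6c^2+1$ labels in such a way that the two ends of every arrow get different labels.

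Record at each vertex $u$, by colors, the pairs of labels of the edges for which $u$ was chosen. An end of such an edge is the only vertex of $Z_u\cap U$ with its label. Hence $vv'$ is an edge of $\Lambda$ exactly when, for some $u$, both $v$ and $v'$ lie in $Z_u\cap U$ and their pair of labels is recorded at $u$. The relation $v\in Z_u$ is definable, so this is expressed by a fixed formula.
\end{proof}

We now remove the overlaps. An \emph{$r$-inflation} of $F$ is obtained in two steps. First subdivide every edge a positive even number of times. Then extend every edge of the result to an $r$-clique, using $r-2$ new vertices.

\begin{lemma}\label{lem:inflate}
Let $\cG$ be hereditary, $r\geq2$ and $0<\beta<\alpha(\cG)$. There are a formula $\phi$ and infinitely many $n$ with the following property. Given a subcubic graph $F$ with at most $n^\beta$ vertices and no isolated vertex, one can compute a colored graph $G$ of $\cG$ with at most $n$ vertices such that $\phi(G)$ is, up to isolated vertices, an $r$-inflation of $F$.
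\end{lemma}

\begin{proof}
Take $c$ from Lemma~\ref{lem:draw} for an exponent strictly between $\beta$ and $\alpha(\cG)$, and put $b=3rc$. For large $n$ that lemma applies to the bipartite graph $F^{(4b+1)}$. We obtain $G$, $\tilde F$, $\eta$ and a definable graph $\Lambda$ of maximum degree at most $3c$. Each edge of $F$ corresponds to a path of $\tilde F$ with more than $4b$ inner vertices.

We choose disjoint \emph{windows} in $\tilde F$, each made of $b$ consecutive inner vertices of one of these paths. On each path, set aside the first $b$ and the last $b$ inner vertices. Give each vertex of $F$ one of the windows set aside next to it. Cut the middle of each path into a positive even number of windows, leaving fewer than $2b$ vertices unused at one end.

The windows are naturally the vertices of a graph $F'$ obtained from $F$ by subdividing each edge a positive even number of times. Two vertices in equal or adjacent windows are at distance at most $5b$ in $\tilde F$.

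Any $j$ windows have at least $jb/c=3rj$ distinct images under $\eta$. By Hall's theorem, we can give each window $3r$ vertices of its image, with no vertex given twice. One of them represents the window. The others provide $r-2$ new vertices for each of the at most three edges of $F'$ at that window. This places an $r$-inflation $H$ of $F$ on a subset of $V(G)$, and the ends of each edge of $H$ are at distance at most $5b$ in $\Lambda$.

Since $\Lambda$ has bounded degree, we can label its vertices with a bounded number of labels so that distinct vertices at distance at most $10b$ get different labels. Record at each vertex the labels of its neighbors in $H$. Then $uv$ is an edge of $H$ exactly when $v$ is within distance $5b$ of $u$ in $\Lambda$ and its label is recorded at $u$. This is expressed by a fixed formula.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:lower}]
Choose $\beta'$ with $\beta<\beta'<\alpha(\cG)$, and let $\phi$ be given by Lemma~\ref{lem:inflate} for $\beta'$. Let $H$ be an $r$-inflation of $F$, and let $F'$ be the intermediate subdivision.

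The graph $F'$ has no triangle, so the $r$-cliques of $H$ correspond to the edges of $F'$. A new vertex in a cover can be replaced by an end of its edge. So the minimum size of a $K_r$-cover of $H$ is the vertex cover number of $F'$. Subdividing an edge twice increases the vertex cover number by one. Hence this minimum is the vertex cover number of $F$ plus $(|V(F')|-|V(F)|)/2$.

Formulas of \textsc{3-Sat} with $N$ clauses reduce in polynomial time to \textsc{Vertex Cover} in subcubic graphs with $O(N)$ vertices~\cite{GJS}. Suppose that the algorithm in the statement exists. For each of the infinitely many $n$ given by Lemma~\ref{lem:inflate}, it yields a randomized algorithm with advice for \textsc{3-Sat} with $N=\Theta(n^{\beta'})$ clauses, running in time $2^{O(N^{\beta/\beta'})}$. Amplifying the success probability and fixing the random bits gives circuits of size $2^{O(N^{\beta/\beta'})}$. This contradicts Hypothesis~\ref{hyp}.
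\end{proof}

\section{Applications}\label{sec:apps}

\subsection{The characterization}

\begin{proof}[Proof of Theorem~\ref{th:struct}]
Item (2) is Lemma~\ref{lem:inflate} with $r=2$. Item (1) is trivial if $\alpha(\cG)=1$. Otherwise $\cG$ is monadically dependent by Lemma~\ref{lem:indep}. Take any $\alpha\in(\alpha(\cG),1)$ and a graph $H=\phi(G)[U]$ of $\phi(\cG)$.

By Lemma~\ref{lem:shrink}, the edges of $H$ are defined by a fixed formula in a coloring of $G[U']$, where $|U'|\lesssim|U|$. Take a decomposition of $G[U']$ whose cuts have rank $O(|U'|^\alpha)$, and restrict it to $U$. The rank of a matrix is at most its number of distinct rows. So by Lemma~\ref{lem:cut}, each cut has rank $\lesssim|U|^\alpha$ in $H$. Therefore $\alpha(\phi(\cG))\leq\alpha$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:char}]
Every $\beta>\alpha(\cG)$ gives the running time in (2), by Theorem~\ref{th:algo}. It also gives the one in (3), by applying Theorem~\ref{th:algo} to the hereditary class $\phi(\cG)$ and using Theorem~\ref{th:struct}(1).

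Conversely, we may always assume $k\leq n$. The problem of Theorem~\ref{th:lower} is a definable covering problem, and it reduces to $K_r$-\cov{} on $\phi(\cG)$ by computing $\phi(G)$. So no $\beta<\alpha(\cG)$ works in (2) or in (3).
\end{proof}

\subsection{Specific classes}
We use the following external results.

\begin{theorem}[\cite{AST,Lee,DN}]\label{th:sqrt}
Graphs excluding a fixed minor and $K_{t,t}$-subgraph-free string graphs have treewidth $O(\sqrt n)$.
\end{theorem}

\begin{theorem}[\cite{CGP}]\label{th:map}
Every map graph is the subgraph induced by one side of a planar bipartite graph in the square of that graph.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{th:apps}]
The classes in (1) and (2) are hereditary, and their rank exponent is at most $1/2$ by Theorem~\ref{th:sqrt}. Complements and fixed powers are defined by formulas. So by Theorem~\ref{th:map}, each class in (3) and (4) is contained in a hereditary class $\phi(\cG)$ with $\alpha(\cG)\leq1/2$. By Theorem~\ref{th:struct}(1), we can apply Theorem~\ref{th:algo} directly to $\phi(\cG)$. The algorithm then only reads the input graph.
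\end{proof}

In the same way, for hereditary classes with balanced separators of size $O(n^\alpha)$, where $\alpha<1$, the question of~\cite{LPSXZ} on induced copies has a positive answer, with exponent $\alpha+\eps$ for every pattern.

\section{Open problems}\label{sec:open}

Our algorithm is randomized and loses a factor $k^\eps$ in the exponent. Can it be made deterministic, and can this factor be made polylogarithmic when the rank-width is $O(n^\alpha)$?

In Theorem~\ref{th:lower} the formula depends on $\beta$, because the number of levels of the skeleton does. We do not know whether every hereditary class with $\alpha(\cG)=1$ has a single definable covering problem that is hard for all $\beta<1$. Nor do we know for which classes the hard problem can be chosen without quantifiers, as in $H$-\cov{}.

For $K_r$-\cov{} alone, the characterization asked for in~\cite{BBGR} remains open. A natural next step is a common generalization of Theorems~\ref{th:bbgr} and~\ref{th:algo}: is $K_r$-\cov{} solvable in time $2^{O(k^{\alpha+\eps})}n^{O(1)}$ on every hereditary class of rank-width $O(\omega^\mu n^\alpha)$?

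\end{document}
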